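\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\R}{{\bf R}}
\newcommand{\E}{{\bf E}}
\newcommand{\rme}{{\rm e}}
\newcommand{\rmd}{\,{\rm d}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\Proof}{\underline{Proof}\hspace{0.1in}}
\newcommand{\Note}{\underline{Note}\hspace{0.1in}}

\title{COMPLETENESS OF THE MODES OF\\ OPEN LASER RESONATORS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the Fox-Li operator has a Riesz basis of root vectors for every
Fresnel number and mirror curvature, and we find the asymptotics of its
eigenvalues and of the norms of its spectral projections. The results extend to
circular mirrors and to resonators with several mirrors. In one dimension we
prove completeness for an arbitrary bounded aperture.
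\end{abstract}

\section{Introduction}

We study the Fox-Li operator
\begin{equation}
(K_\omega f)(x)=\int_{-1}^1 \rme^{i\omega(gx^2-2xy+gy^2)}f(y)\rmd y\label{FL}
\end{equation}
on $L^2(-1,1)$, where $\omega>0$ and $g\in\R$. It is compact and its kernel is
symmetric, but it is not normal in general. We wish to decide whether its root
vectors, that is its eigenvectors and generalized eigenvectors, span the space,
and if so whether expansions in terms of them converge.

The operator goes back to \cite{FL} and describes one transit of light between
two strip mirrors. Its eigenvectors are the modes of the resonator, $\omega/\pi$
is the Fresnel number, and $g=1$ corresponds to plane mirrors. In the confocal
case $g=0$ the modes are the prolate spheroidal functions, \cite{SP}. For other
kernels of this type even the existence of an eigenvalue needed proof,
\cite{NM,Co,Ho}. The strongest general statement known to us is that there are
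infinitely many eigenvalues for all $\omega$ outside a countable set; see
\cite{CH,BBIN}. For large $\omega$ the pseudospectra were studied in \cite{La},
the singular values in \cite{BBIN}, and the condition numbers of the eigenvalues
in \cite{Be,TE}. Mode expansions are in constant use in optics, with the warning
that completeness is not guaranteed, \cite{Si}. To our knowledge that question
has stayed open since the 1960s.

We show that $K_\omega$ has a Riesz basis of root vectors for all $\omega$ and
$g$. Its eigenvalues $\lambda_n$ and spectral projections $\Pi_n$ satisfy
\begin{equation}
\lambda_n\sim\pi\rme^{ig\omega}\frac{(-i\omega/2)^n}{n!},\qquad
\|\Pi_n\|\to I_0(g\omega)\label{asymp}
\end{equation}
as $n\to\infty$, where $I_0$ is the modified Bessel function. Except for a
discrete set of $\omega$, no generalized eigenvectors are needed.

The method involves the quasi-orthogonal polynomials of Davies's paper \cite{D}. Put $\sigma(x)=\rme^{i\omega gx^2}$.
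Then $K_\omega$ is a sum of rank one operators built from the functions
$x^n\sigma(x)$, with factorially decreasing coefficients. This suggests comparing
its high modes with $p_n\sigma$, where the polynomials $p_n$ are orthogonal for
the complex weight $\sigma^2$, no complex conjugates being taken. Davies produces
such quasi-orthogonal polynomials by applying a complex dilation to the
orthonormal polynomials of a positive weight. The dilation is triangular in that
basis, so a lower bound can be read off from its diagonal. A complex dilation
does not preserve a bounded interval, and we use another triangular
map. This map is bounded and invertible, which is why our $\|\Pi_n\|$ stay
bounded, whereas those of the complex harmonic oscillator grow exponentially,
\cite{D,DK}.

We work in the following setting. Let $B$ be the unit ball in $\R^d$, where $d=1$
or $d=2$, and for real $c\neq0$ put
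\[
(F_cf)(x)=\int_B\rme^{icx\cdot y}f(y)\rmd y.
\]
Let $s(x)=x$ if $d=1$ and $s(x)=2|x|^2-1$ if $d=2$. A weight is called admissible
if it has the form $w=\rme^{q(s)}$ with a complex-valued $q\in C^\infty[-1,1]$.
Our main theorem concerns
\begin{equation}
K=F_{c_m}w_m\cdots F_{c_1}w_1\label{K}
\end{equation}
with admissible $w_j$. Up to similarity and a constant factor, this is the
Fresnel round trip operator of a resonator with $m$ strip mirrors, or $m$ coaxial
circular mirrors. The sizes, curvatures and reflectivities of the mirrors may
differ, and strip mirrors may be tilted or displaced.

Sections 2 to 4 prepare for the main theorem, which is proved in Section 5. In
Section 6 we replace the interval by any bounded measurable set.

\section{The Triangular Factorization}

We first split $L^2(B)$ into subspaces, called channels, which reduce $F_c$ and
all admissible weights. If $d=1$ the only channel is the whole space, $e_n$ is
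the $n$th normalized Legendre polynomial, and we put $\ell=0$, $\nu_n=n$. If
$d=2$ the channels consist of the functions $f(r)\cos\ell\theta$, $\ell\geq0$, or
$f(r)\sin\ell\theta$, $\ell\geq1$. Here $e_n$ is the normalized Zernike
polynomial with radial factor proportional to $r^\ell P_n^{(0,\ell)}(2r^2-1)$,
and $\nu_n=\ell+2n$. In both cases $e_n$ is real, has degree $\nu_n$, and is
orthogonal to all polynomials of lower degree. Moreover
\begin{equation}
\sum_{n\geq0}(\nu_n+1)^{-2}\leq2(\ell+1)^{-1}.\label{sum}
\end{equation}

We identify operators on a channel with their matrices. The transpose of $A$ is
$A^t$, its Hilbert-Schmidt norm is $\|A\|_2$, and $(\cdot,\cdot)$ is the bilinear
pairing. The orthogonal projection onto the span of $e_0,\dots,e_{n-1}$ is $P_n$,
and $P_n^\perp=I-P_n$.

Multiplication by $s$ is a Jacobi matrix,
$Je_n=a_{n+1}e_{n+1}+b_ne_n+a_ne_{n-1}$ with $a_0=0$. If $d=1$ then
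$a_n=n(4n^2-1)^{-1/2}$ and $b_n=0$. If $d=2$ then
\[
a_n=\frac{\nu_n^2-\ell^2}{2\nu_n\sqrt{\nu_n^2-1}}\quad(n\geq1),\qquad
b_n=\frac{\ell^2}{\nu_n(\nu_n+2)},
\]
with $b_0=0$ when $\ell=0$. Thus $a_n\to1/2$ and $b_n\to0$ in each channel, and
\begin{equation}
|a_{n+1}-a_n|+|b_{n+1}-b_n|\leq C(\nu_n+1)^{-1}\label{slow}
\end{equation}
with an absolute constant. We shall also use the inequality
\begin{equation}
\|[f(X),Y]\|_2\leq{\rm Lip}(f)\,\|[X,Y]\|_2\label{lip}
\end{equation}
for bounded $Y$, bounded self-adjoint $X$, and $f$ Lipschitz on the spectrum of
$X$, \cite{Ki}.

Expand $q=\sum q_kT_k$ in Chebyshev polynomials and put
\[
|q|_*=\sum_{k\geq0}(k+1)^3|q_k|,\qquad
h(\zeta)=\exp\Big\{\frac12\sum_{k\geq1}q_k\zeta^k\Big\}.
\]
We write $\|h\|$ for the $L^2$ norm with respect to normalized measure on the
unit circle.

\begin{lemma}\label{factor}
In every channel an admissible weight can be written as
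\[
w=U^t\Lambda U+R,
\]
where $U^{\pm1}$ are upper triangular with unit diagonal, $\Lambda$ is diagonal,
and
\[
\|U^{\pm1}\|\leq C,\qquad\|\Lambda^{\pm1}\|\leq C,\qquad
\|R\|_2\leq C|q|_*^2(\ell+1)^{-1/2}.
\]
The constant depends only on an upper bound for $|q|_*$. As $n\to\infty$ we have
$\Lambda_{nn}\to\rme^{q_0}$, $\|U^te_n\|\to\|h\|$ and $\|U^{-1}e_n\|\to\|1/h\|$.
\end{lemma}

\Proof Let $J_-$, $J_0$, $J_+$ be the strictly lower, diagonal and strictly upper
parts of $J$. By (\ref{sum}) and (\ref{slow}) their commutators have
Hilbert-Schmidt norms at most $C(\ell+1)^{-1/2}$. The same therefore holds for
the commutator of any two of the operators
\[
J(\theta)=\rme^{i\theta}J_-+J_0+\rme^{-i\theta}J_+,
\]
each of which is conjugate to $J$ by a diagonal unitary matrix.

The $r$th diagonal of $T_k(J)$ vanishes if $|r|>k$, and is the $r$th Fourier
coefficient of $T_k(J(\theta))$. Hence it has norm at most $1$. Using (\ref{lip})
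twice, with $|T_k'|\leq k^2$, we see that its commutator with any diagonal of
$T_l(J)$ has Hilbert-Schmidt norm at most $Ck^2l^2(\ell+1)^{-1/2}$. It follows by
summation that the three parts $A_-$, $A_0$, $A_+$ of $q(J)$ have norms at most
$|q|_*$, and that their commutators have Hilbert-Schmidt norms at most
$C|q|_*^2(\ell+1)^{-1/2}$.

Put $U=\rme^{A_+}$ and $\Lambda=\rme^{A_0}$, so that $U^t=\rme^{A_-}$. The bound
on $R$ comes from two applications of
\[
\|\rme^{X+Y}-\rme^X\rme^Y\|_2\leq\rme^{\|X\|+\|Y\|}\|[X,Y]\|_2,
\]
which is proved by reordering the terms of the power series.

Finally, shift the index by $n$ and let $n\to\infty$. Then $J$ converges strongly
to $(S+S^{-1})/2$, where $S$ is the bilateral shift. Therefore $A_0$ converges
strongly to $q_0$, and $A_\mp$ to $\frac12\sum_{k\geq1}q_kS^{\pm k}$. This gives
the three limits.

\medskip
The polynomials $U^{-1}e_n$ have the same leading terms as $e_n$ and are
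quasi-orthogonal for $w$ up to a square summable error. They play the part of the
dilated polynomials in \cite{D}. Triangularity now yields the lower bound that we
need. The argument is that of the finite section method, \cite{GF}, which was
applied to complex weights on an interval in \cite{Ma}.

\begin{lemma}\label{section}
Let $G=U^t\Lambda U+R$ be invertible, where $U^{\pm1}$ are upper triangular,
$\Lambda$ is diagonal, these operators and $\Lambda^{-1}$ have norms at most $M$,
and $R$ is compact. Then the inverses of $P_nGP_n$ on the range of $P_n$ exist
and are uniformly bounded for large $n$. If $\|R\|\leq1/(2M^3)$ they exist for
all $n$ and have norms at most $2M^3$.
\end{lemma}

\Proof Write $G=U^t\Lambda(I+R')U$, so that $I+R'$ is invertible and $R'$ is
compact with $\|R'\|\leq M^3\|R\|$. Since $U^{\pm1}$ preserve the range of $P_n$,
\[
P_nGP_n=(P_nUP_n)^t\,\Lambda\,(I+P_nR'P_n)\,(P_nUP_n),
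\]
and $P_nUP_n$ has inverse $P_nU^{-1}P_n$. It remains to observe that $P_nR'P_n$
converges in norm to $R'$.

\section{The Finite Fourier Transform}

The eigenfunctions of $F_c$ were found in \cite{SP,Sl}, and the decay of the
eigenvalues is classical, \cite{Wi}. We require estimates which are uniform in
$\ell$, so we give a proof. It depends on the fact that the generator
${\cal E}=x\cdot\nabla$ of dilations is triangular, with
\begin{equation}
({\cal E}e_n,e_n)=\nu_n.\label{diag}
\end{equation}

\begin{lemma}\label{prolate}
Each channel has a real orthonormal basis $\psi_n$, depending continuously on
$c$, such that $F_c\psi_n=\mu_n\psi_n$ with $\mu_n\neq0$, and
\begin{equation}
\|\psi_n-e_n\|\leq2c^2(\nu_n+1)^{-1}.\label{close}
\end{equation}
There are $\tau_n>0$, independent of $c$, with
$\tau_{n+1}/\tau_n\leq(\nu_n+1)^{-1}$ and
\begin{equation}
\mu_n=(ic)^{\nu_n}\tau_n\exp\{O(c^2/(\nu_n+1))\}\label{mu}
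\end{equation}
whenever $|c|\leq c_0$ and $c^2\leq\nu_n+1$. The implied constant depends only on
$c_0$. If $d=1$ then $\tau_n\sim\pi4^{-n}/n!$.
\end{lemma}

\Proof If $d=1$ we treat even and odd functions separately, so that in all cases
the degrees which occur differ by multiples of $2$. Slepian's operator
\[
L_c=-\nabla^2+{\cal E}^2+d\,{\cal E}+c^2|x|^2
\]
commutes with $F_c$, and $L_0e_k=\nu_k(\nu_k+d)e_k$. For $c\neq0$ the matrix of
$L_c$ is tridiagonal with non-zero off-diagonal entries, so its eigenvalues
$\chi_n$ are simple. Its normalized eigenvectors $\psi_n$ may thus be chosen real
and analytic in $c\in\R$, with $\psi_n=e_n$ at $c=0$. For $c\neq0$ they are
eigenvectors of the injective operator $F_c$, and hence entire functions. By the
min-max principle $0\leq\chi_n-\nu_n(\nu_n+d)\leq c^2$.

Fix $n$ and write $\nu=\nu_n$ and $\psi_n=\sum\beta_ke_k$. We may assume that
$c^2\leq\nu+1$, since (\ref{close}) is trivial otherwise. For $k\neq n$ we have
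\begin{equation}
\beta_k=\frac{c^2(|x|^2\psi_n,e_k)}{\chi_n-\nu_k(\nu_k+d)},\label{beta}
\end{equation}
and the denominator has modulus at least
$\frac12|\nu_k-\nu|(\nu_k+\nu+d)\geq\nu+1$. Hence
$1-\beta_n^2\leq c^4(\nu+1)^{-2}$. By continuity $\beta_n\geq0$, and
(\ref{close}) follows.

For real $f$ the divergence theorem gives
\begin{equation}
\int_{\partial B}f^2=d\,\|f\|^2+2({\cal E}f,f).\label{div}
\end{equation}
By (\ref{diag}) we deduce that $e_k=\sqrt{2\nu_k+d}\;Y$ on $\partial B$, where
$Y$ has norm $1$ and does not depend on $k$. So $\psi_n=bY$ there, with
$b=\sum\beta_k\sqrt{2\nu_k+d}$. We claim that
\begin{equation}
b=\sqrt{2\nu+d}+O(c^2(\nu+1)^{-3/2}).\label{b}
\end{equation}
The term $k=n$ gives the main term with an error of this size. In the other terms
we replace $\psi_n$ by $e_n$ on the right of (\ref{beta}). By (\ref{close}) and
the Schwarz inequality this costs at most
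\[
\frac{2c^4}{\nu+1}\Big(\sum_{k\neq n}
\frac{4(2\nu_k+d)}{(\nu_k-\nu)^2(\nu_k+\nu+d)^2}\Big)^{1/2}
=O(c^4(\nu+1)^{-3/2}).
\]
Only the terms with $\nu_k=\nu\pm2$ remain. Their denominators are
$\mp4\nu+O(1)$. The two matrix elements of $|x|^2$ differ by $O(1/(\nu+1))$,
according to (\ref{slow}), a missing element being counted as zero. The two terms
therefore cancel to leading order, and (\ref{b}) is proved.

Since $c\,\partial_cF_c={\cal E}F_c$ and $F_c^t=F_c$, differentiating
$\mu_n=(F_c\psi_n,\psi_n)$ gives
\[
c\,\partial_c\mu_n/\mu_n=({\cal E}\psi_n,\psi_n)=(b^2-d)/2
=\nu+O(c^2/(\nu+1)).
\]
To integrate this we need the behaviour as $c\to0$. Because $e_n$ is orthogonal
to polynomials of lower degree, the identity
$\mu_n\beta_n=(\psi_n,F_ce_n)$ shows that
\[
\mu_n/(ic)^\nu\to\tau_n:=\frac1{\nu!}\int_B\int_B(x\cdot y)^\nu
e_n(x)e_n(y)\rmd x\rmd y.
\]
If $d=1$ then $\tau_n=1/(n!\,\gamma_n^2)$, where $\gamma_n\sim2^n\pi^{-1/2}$ is
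the leading coefficient of $e_n$. If $d=2$ the power series of the Bessel
function gives $\tau_n=2\pi2^{-\nu}/(n!\,(n+\ell)!\,\gamma_n^2)$, where
$\gamma_n$ is the leading coefficient of the radial factor normalized in
$L^2(r\rmd r)$. This proves (\ref{mu}). In the two cases $\tau_{n+1}/\tau_n$
equals
\[
\frac{a_{n+1}^2}{n+1}\qquad\mbox{and}\qquad
\frac{a_{n+1}^2}{16(n+1)(n+\ell+1)},
\]
and both are at most $(\nu_n+1)^{-1}$.

\section{Graded Products}

In this section
\[
Z=D_mG_m\cdots D_1G_1
\]
acts on $l^2$. Each $G_j$ is bounded and invertible, and each $D_j$ is diagonal
with non-zero entries $\mu_{j,n}$ tending to $0$. We list the eigenvalues
$\lambda_0,\lambda_1,\dots$ of $Z$ in order of decreasing modulus and with
algebraic multiplicity, adding zeros if the list is finite. For finite graded
matrices see \cite{SZ}. The next proof uses Hadamard's graph transform.

\begin{lemma}\label{split}
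Given $M\geq1$ and $m$, there exist $\eps_*>0$ and $C$ with the following
property. Suppose that for some $n\geq1$, some $\eps\leq\eps_*$ and all $j$
\[
\|G_j\|\leq M,\qquad\|(P_nG_jP_n)^{-1}\|\leq M,\qquad
\sup_{k\geq n}|\mu_{j,k}|\leq\eps\min_{k<n}|\mu_{j,k}|.
\]
Then $|\lambda_{n-1}|>|\lambda_n|$, and the spectral subspace ${\cal M}_n$ of
$\lambda_0,\dots,\lambda_{n-1}$ is the graph of an operator from the range of
$P_n$ to that of $P_n^\perp$, of norm at most $C\eps$.
\end{lemma}

\Proof Write $G_j$ in blocks $G^{11},G^{12},G^{21},G^{22}$ with respect to $P_n$
and $P_n^\perp$, suppressing $j$, and write $D_j=D_j^+\oplus D_j^-$. On the ball
$\|X\|\leq1/(2M^2)$ we have $\|(G^{11}+G^{12}X)^{-1}\|\leq2M$, and
\[
Y_j(X)=(G^{21}+G^{22}X)(G^{11}+G^{12}X)^{-1}
\]
is bounded and Lipschitz, with constants depending only on $M$. The operator
$D_jG_j$ maps the graph of $X$ onto that of
\[
\Phi_j(X)=D_j^-Y_j(X)(D_j^+)^{-1}.
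\]
Both the bound and the Lipschitz constant of $\Phi_j$ are at most $C\eps$. For
small $\eps$ the contraction mapping theorem provides
$X_0,\dots,X_m$ with $X_j=\Phi_j(X_{j-1})$, $X_m=X_0$ and $\|X_j\|\leq C\eps$. If
$S_j=\left(\begin{smallmatrix}I&0\\X_j&I\end{smallmatrix}\right)$ then
\[
S_j^{-1}D_jG_jS_{j-1}=
\begin{pmatrix}D_j^+(G^{11}+G^{12}X_{j-1})&D_j^+G^{12}\\
0&D_j^-(G^{22}-Y_j(X_{j-1})G^{12})\end{pmatrix}.
\]
Multiplying these identities, we find that $S_0^{-1}ZS_0$ is block triangular.
The $n$ eigenvalues of its first block have modulus at least
$\prod_j(2M\|(D_j^+)^{-1}\|)^{-1}$. Its second block has norm at most
$\prod_jC\|D_j^-\|$, which is strictly smaller when $\eps$ is small. Hence
${\cal M}_n$ is the graph of $X_0$.

\begin{theorem}\label{graded}
Suppose that $G_j=U_j^t\Lambda_jU_j+R_j$, where $U_j^{\pm1}$ are upper triangular
with unit diagonal, $\Lambda_j$ is diagonal, and $U_j^{\pm1}$, $\Lambda_j^{\pm1}$
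have norms at most $M$. Put $\eps_0=0$ and
$\eps_n=\max_j|\mu_{j,n}/\mu_{j,n-1}|$, and assume that
\[
\eta^2:=\sum_n\eps_n^2+\sum_j\|R_j\|_2^2<\infty.
\]
Then there is a bounded invertible $V$, with $V-U_1^{-1}$ Hilbert-Schmidt, such
that every $Ve_n$ is a root vector of $Z$. For large $n$ the eigenvalue
$\lambda_n$ is simple, $Ve_n$ is its eigenvector, and
\[
\lambda_n\sim\prod_{j=1}^m\mu_{j,n}(\Lambda_j)_{nn}.
\]
There are $\eta_0>0$ and $C$, depending only on $M$ and $m$, such that if
$\eta\leq\eta_0$ then all eigenvalues are simple and one can have
$\|V^{\pm1}\|\leq C$.
\end{theorem}

\Proof The numbers
\[
\eta_n=\eps_n+\eps_{n+1}+\sum_j\|R_jU_j^{-1}e_n\|
\]
satisfy $\sum\eta_n^2\leq C\eta^2$. By Lemma~\ref{section} there is $n_0$ such
that Lemma~\ref{split} applies with $\eps=\eps_n$ for all $n\geq\max(n_0,1)$, and
such that $\eta_n$ is as small as required below for $n\geq n_0$. The same is
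true for the cyclic rearrangements of $Z$, and for
\[
Z'=D_1G_2^t\cdots D_{m-1}G_m^t\,D_mG_1^t=(G_1^t)^{-1}Z^tG_1^t.
\]
All of these operators have the same eigenvalues as $Z$. If $\eta$ is small we
can take $n_0=0$, and every constant below depends only on $M$ and $m$.

Let $n\geq n_0$. Lemma~\ref{split} at $n$ and $n+1$ shows that $\lambda_n$ is
simple and non-zero. Its unit eigenvector $\phi$ lies in ${\cal M}_{n+1}$, so
$\|P_{n+1}^\perp\phi\|\leq C\eps_{n+1}$. Also $(G_1\phi,v)=0$ for all $v$ in the
spectral subspace of $Z'$ associated with $\lambda_0,\dots,\lambda_{n-1}$. That
subspace is a graph too, so $\|P_nG_1\phi\|\leq C\eps_n$.

Put $u=U_1^{-1}e_n$ and $\alpha=(\phi,e_n)$. By triangularity
$y=P_{n+1}\phi-\alpha u$ lies in the range of $P_n$, and $P_nG_1u=P_nR_1u$. Hence
\[
P_nG_1y=P_nG_1\phi-P_nG_1P_{n+1}^\perp\phi-\alpha P_nR_1u=O(\eta_n).
\]
Lemma~\ref{section} gives $y=O(\eta_n)$. In particular $|\alpha|\geq1/(2M)$, and
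\begin{equation}
\phi=(\phi,e_n)\{U_1^{-1}e_n+O(\eta_n)\}.\label{vec}
\end{equation}

Now let $\phi^{(0)}=\phi$, $\phi^{(j)}=D_jG_j\phi^{(j-1)}$ and
$\alpha_j=(\phi^{(j)},e_n)$. Each $\phi^{(j-1)}$ is an eigenvector of a cyclic
rearrangement of $Z$, so it satisfies (\ref{vec}) with $U_j$ in place of $U_1$.
Therefore
\[
\alpha_j=\mu_{j,n}\,\alpha_{j-1}\{(\Lambda_j)_{nn}+O(\eta_n)\}.
\]
Since $\alpha_m=\lambda_n\alpha_0$, this yields the formula for $\lambda_n$.

Define $Ve_n=\phi/\alpha$ for $n\geq n_0$, and let the first $n_0$ columns of $V$
be a basis of ${\cal M}_{n_0}$ consisting of root vectors. By (\ref{vec}),
$V-U_1^{-1}$ is Hilbert-Schmidt, so $V$ is a Fredholm operator of index zero. Its
range contains every ${\cal M}_n$, and for each $f$
\[
{\rm dist}(f,{\cal M}_n)\leq\|P_n^\perp f\|+C\eps_n\|f\|\to0.
\]
So $V$ is invertible, as in Bari's theorem, \cite{GK}. If $\eta$ is small then
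$\|V-U_1^{-1}\|\leq C\eta$, which gives the last statement.

\section{The Spectral Expansion}

Let $q_{j,0}$ and $h_j$ be the quantities $q_0$ and $h$ associated with $w_j$.

\begin{theorem}\label{main}
The operator (\ref{K}) has a Riesz basis of root vectors in $L^2(B)$, all but
finitely many of which are eigenvectors. Its restriction to any channel has at
most finitely many multiple eigenvalues, and the eigenvalues and spectral
projections of that restriction satisfy
\[
\lambda_n\sim\prod_{j=1}^m\rme^{q_{j,0}}(ic_j)^{\nu_n}\tau_n,\qquad
\|\Pi_n\|\to\|h_1\|\,\|1/h_1\|.
\]
\end{theorem}

\Proof Fix a channel. By Lemma~\ref{prolate}, $F_{c_j}=\Psi_jD_j\Psi_j^{-1}$ with
$D_j$ diagonal and $\Psi_j$ unitary. By (\ref{sum}) and (\ref{close}),
$\|\Psi_j-I\|_2\leq C(\ell+1)^{-1/2}$. Putting $\Psi_0=\Psi_m$, we have
\[
\Psi_m^{-1}K\Psi_m=D_mG_m\cdots D_1G_1,\qquad G_j=\Psi_j^{-1}w_j\Psi_{j-1}.
\]
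The $G_j$ are invertible. By Lemma~\ref{factor} they have the form required in
Theorem~\ref{graded}, with $M$ independent of $\ell$ and
$\|R_j\|_2\leq C(\ell+1)^{-1/2}$. By (\ref{mu}), $\eps_{n+1}\leq C/(\nu_n+1)$ as
soon as $\nu_n+1\geq\max_jc_j^2$. Hence $\eta<\infty$ in every channel, and
$\eta\to0$ as $\ell\to\infty$.

Theorem~\ref{graded} now provides a Riesz basis $\Psi_mVe_n$ of each channel. In
all but finitely many channels it consists of eigenvectors and
$\|V^{\pm1}\|\leq C$. The union of these bases is therefore a Riesz basis of
$L^2(B)$.

The formula for $\lambda_n$ follows from Theorem~\ref{graded} and
Lemmas~\ref{factor} and~\ref{prolate}. Since $V-U_1^{-1}$ and $V^{-1}-U_1$ are
compact,
\[
\|\Pi_n\|=\|Ve_n\|\,\|(V^{-1})^te_n\|=\|U_1^{-1}e_n\|\,\|U_1^te_n\|+o(1),
\]
and the limit is given by Lemma~\ref{factor}.

\medskip
\Note Rectangular mirrors lead to a tensor product of two operators with $d=1$,
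and so also have a Riesz basis of root vectors. For $d=2$ some restriction on the
weight is necessary. If $w=\rme^{i\theta}$ in polar coordinates, then rotations
conjugate $F_cw$ to all of its unimodular multiples. Being compact and injective,
it has no eigenvalues at all.

\begin{theorem}\label{foxli}
For all $\omega>0$ and $g\in\R$ the operator (\ref{FL}) has a Riesz basis of root
vectors, and (\ref{asymp}) holds. For fixed $g$, the set $\Sigma$ of $\omega>0$
for which $K_\omega$ has a multiple eigenvalue has no accumulation point in
$[0,\infty)$. If $\omega\notin\Sigma$ then
\[
K_\omega^kf=\sum_{n=0}^\infty\lambda_n^k\,\Pi_nf
\]
converges unconditionally for every $f\in L^2(-1,1)$ and every integer $k\geq0$.
\end{theorem}

\Proof Multiplication by $\sigma$ is unitary, and
$\sigma^{-1}K_\omega\sigma=F_{-2\omega}\,\sigma^2$. For this weight
$q=ig\omega(T_0+T_2)$ and $h(\zeta)=\exp(ig\omega\zeta^2/2)$, so
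\[
\|h\|^2=\|1/h\|^2=\frac1{2\pi}\int_0^{2\pi}\rme^{g\omega\sin2\theta}\rmd\theta
=I_0(g\omega).
\]
Theorem~\ref{main} gives all of the assertions except the one about $\Sigma$.

Lemmas~\ref{factor} and~\ref{prolate} show that $\eta\to0$ as $\omega\to0$, with
$M$ bounded. So small values of $\omega$ do not lie in $\Sigma$. Next fix
$\omega_0>0$. By (\ref{close}) and dominated convergence, $\Psi_1$ is norm
continuous in $\omega$, and hence so is $G_1$. The $\mu_n$ are continuous and
non-zero, and (\ref{mu}) is locally uniform. There is therefore an $n_1$ such
that Lemma~\ref{split} applies for all $n\geq n_1$ and all $\omega$ near
$\omega_0$. For these $\omega$, the set $\Sigma$ is the zero set of the
discriminant of $\prod_{n<n_1}(\lambda-\lambda_n)$. This discriminant is analytic
in $\omega$, because the eigenvalues concerned are separated from the rest of the
spectrum. The accumulation points of $\Sigma$ thus form an open and closed subset
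of $(0,\infty)$. It omits small $\omega$, so it is empty.

\medskip
\Note Any Riesz basis of root vectors has condition number at least
$\lim\|\Pi_n\|=I_0(g\omega)$. If $g\neq0$ this grows exponentially with the
Fresnel number, so the expansion converges but is very badly conditioned. Our
estimates are for fixed $\omega$, and do not describe the leading eigenvalues as
$\omega\to\infty$.

\section{Arbitrary Apertures}

Let $\Omega$ be a measurable set of positive measure, contained in a compact
interval $I\subset\R$. An example is a strip mirror with coupling slits. We now
let $e_n$ be the orthonormal polynomials of $L^2(\Omega)$, with leading
coefficients $\gamma_n>0$, and define $P_n$, $J$ and $a_n=\gamma_{n-1}/\gamma_n$
accordingly. Nothing is known about $J$ except that it is bounded, so
Lemma~\ref{factor} is not available. We shall see that a lower bound along a
subsequence is enough for completeness.

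The first lemma adapts the block structure of the Pad\'e table, \cite{Gr}, to
right limits of $J$. Right limits are used in a related way in \cite{BD}.

\begin{lemma}\label{normal}
Let $w$ be Lipschitz on $I$ with $|w|=1$. Let $\beta_n$ be a bounded real
sequence with $\beta_{n+1}-\beta_n\to0$, and put $w_n(x)=w(x)\rme^{i\beta_nx}$.
Then
\[
\limsup_{n\to\infty}|\det(P_nw_nP_n)|>0.
\]
\end{lemma}

\Proof Put $H_n=P_n^\perp w_nP_n$. Since $w_n$ is unitary,
$|\det(P_nw_nP_n)|^2=\det(I-H_n^*H_n)$. The norms $\|H_n\|_2$ are bounded, by
(\ref{lip}). It suffices to prove that $\liminf\|H_n\|<1$.

Choose $n_k\to\infty$ so that $\beta_{n_k}\to\beta$, and so that $J$, shifted by
$n_k$, converges entrywise to a two-sided Jacobi matrix $\tilde J$. The operator
$W=w(\tilde J)\rme^{i\beta\tilde J}$ is unitary and symmetric. Let $\tilde P_r$
be the projection onto the coordinates less than $r$. Uniform approximation by
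polynomials shows that $\tilde H_r=\tilde P_r^\perp W\tilde P_r$ is compact and
that $\|H_{n_k+r}\|\to\|\tilde H_r\|$ for each integer $r$.

Suppose that $\|\tilde H_r\|=1$ for all $r$. Then no off-diagonal entry of
$\tilde J$ vanishes. Moreover the norm is attained, so for each $r$ there is a
vector $v\neq0$ with $a(v)<r\leq b(v)$. Here $a(v)$ is the largest index in the
support of $v$, and $b(v)$ is the smallest index in the support of $Wv$. Choose a
polynomial $p$ with $\|W-p(\tilde J)\|<1$. Then $p(\tilde J)v$ is not orthogonal
to $Wv$, so $b(v)-a(v)\leq\deg p$.

Among all such vectors, for all $r$, take $v$ with $b(v)-a(v)$ maximal. Take $u$
corresponding to $r=b(v)+1$, so that $a(u)\leq b(v)<b(u)$. Maximality implies
that $a(u)>a(v)$. With $k=b(v)-a(u)\geq0$, consider the identity
\[
(\tilde J^ku,Wv)=(\tilde J^kWu,v).
\]
On the left the supports meet only at the index $b(v)$, where both entries are
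non-zero. On the right the first vector is supported in indices at least
$b(u)-k>a(u)>a(v)$, so the pairing vanishes. This is a contradiction.

\medskip
The second lemma is a known central limit theorem. The proof is by Stein's method
for eigenfunctions, \cite{Me}.

\begin{lemma}\label{clt}
Let $X$ be a real diagonal $n\times n$ matrix with entries in $I$, and put
$\xi=n^{-1}\tr X$ and $v=n^{-1}\tr(X-\xi)^2$. If $Q$ is Haar distributed on the
unitary group and $c\in\R$, then
\[
\int\rme^{ic\,\tr(XQXQ^*)}\rmd Q=\rme^{icn\xi^2-c^2v^2/2}+o(1)
\]
as $n\to\infty$, uniformly in $X$.
\end{lemma}

\Proof Subtracting $\xi$ from $X$ reduces us to the case $\xi=0$. Put $Y=QXQ^*$
and $f=\tr XY$. For the Hilbert-Schmidt metric on the group we have
$\nabla^2f=-2nf$ and
\[
|\nabla f|^2=\|[X,Y]\|_2^2=2\,\tr X^2Y^2-2\,\tr XYXY.
\]
By Voiculescu's theorem, \cite[Sect.~5.4]{AGZ}, $X$ and $Y$ are asymptotically
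free along any sequence for which the spectral distributions of $X$ converge. So
the bounded quantity $|\nabla f|^2/(2n)-v^2$ tends to $0$ in mean, uniformly in
$X$ by compactness. Integration by parts shows that
$\varphi(t)=\int\rme^{itf}\rmd Q$ satisfies
\[
\varphi'(t)=-\frac t{2n}\int|\nabla f|^2\rme^{itf}\rmd Q
=-tv^2\varphi(t)+o(1)
\]
uniformly for $|t|\leq|c|$. Since $\varphi(0)=1$, we obtain
$\varphi(c)=\rme^{-c^2v^2/2}+o(1)$.

\begin{theorem}\label{aperture}
Let $c\neq0$ be real and let $w$ be Lipschitz on $I$ with $|w|=1$. Then the root
vectors of
\[
(Kf)(x)=\int_\Omega\rme^{icxy}w(y)f(y)\rmd y
\]
are complete in $L^2(\Omega)$. In particular the root vectors of (\ref{FL})
remain complete when $(-1,1)$ is replaced by $\Omega$.
\end{theorem}

\Proof We use Fredholm's formulae
\[
{\cal D}(z)=\sum_{n\geq0}(-z)^nt_n,\qquad
{\cal D}(z)K(I-zK)^{-1}=\sum_{n\geq1}(-z)^{n-1}B_n.
\]
Here $t_n$ is $1/n!$ times the integral of $\det[K(x_j,x_k)]$ over $\Omega^n$.
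The kernel $B_n(x_1,y_1)$ is $1/(n-1)!$ times the integral of $\det[K(x_j,y_k)]$
over $x_j=y_j\in\Omega$, $2\leq j\leq n$. The Harish-Chandra-Itzykson-Zuber
formula, \cite{IZ}, states that
\[
\det[\rme^{icx_jy_k}]=\prod_{j<n}\frac{(ic)^j}{j!}\;{\cal V}(x){\cal V}(y)
\int\rme^{ic\,\tr(XQYQ^*)}\rmd Q,
\]
where ${\cal V}$ is the Vandermonde determinant and $X$, $Y$ are diagonal with
entries $x_j$, $y_j$. Put
\[
\delta_j=\frac{|c|^j}{j!\,\gamma_j^2},\qquad\rho_n=\prod_{j<n}\delta_j.
\]
We have $\int_{\Omega^n}{\cal V}^2=n!\prod_{j<n}\gamma_j^{-2}$, and the integral
over $Q$ has modulus at most $1$. The Schwarz inequality therefore gives
\begin{equation}
|t_n|\leq\rho_n,\qquad\|B_n\|_2\leq n\rho_n.\label{upper}
\end{equation}

For a lower bound, let $\E$ denote expectation for the probability density on
$\Omega^n$ proportional to ${\cal V}^2$. Then
\[
|t_n|/\rho_n=\Big|\E\Big[\prod_jw(x_j)\int\rme^{ic\,\tr(XQXQ^*)}\rmd Q\Big]\Big|.
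\]
We recall the standard identities $\E\prod f(x_j)=\det(P_nfP_n)$ and
$\E\sum f(x_j)=\tr(P_nfP_n)$, and that $\sum f(x_j)$ has variance
$\frac12\|[P_n,f]\|_2^2$ if $f$ is real. These variances are bounded for $f=x$
and $f=x^2$.

Let $\xi$ and $v$ be as in Lemma~\ref{clt}, with means $\xi_n$ and $v_n$. Both
means are bounded, and $\xi_{n+1}-\xi_n=O(1/n)$. The variance bounds show that
$v-v_n$ and
\[
n(\xi-\xi_n)^2=n\xi^2-2\xi_n\sum_jx_j+n\xi_n^2
\]
tend to $0$ in probability. Lemma~\ref{clt} and bounded convergence give
\[
|t_n|/\rho_n=\rme^{-c^2v_n^2/2}\,|\det(P_nw_nP_n)|+o(1),\qquad
w_n(x)=w(x)\rme^{2ic\xi_nx}.
\]
By Lemma~\ref{normal} there is $\kappa>0$ such that $|t_n|\geq\kappa\rho_n$ for
infinitely many $n$.

Now $\delta_j/\delta_{j-1}=|c|a_j^2/j=O(1/j)$. Put
$r_n=(\delta_{n-1}\delta_n)^{-1/2}$ and
$\theta_n=(\delta_n/\delta_{n-1})^{1/2}$, so that $\theta_n\to0$ and
$n/r_n\to0$. For large $n$ and all $k$ we have
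\[
\rho_kr_n^k\leq\theta_n^{|k-n|}\rho_nr_n^n.
\]
Together with (\ref{upper}), this implies for infinitely many $n$ that
\[
|{\cal D}(z)|\geq\kappa\rho_nr_n^n/2,\qquad
\|K(I-zK)^{-1}\|\leq Cn/r_n
\]
on the whole circle $|z|=r_n$.

We finish by Keldysh's argument, \cite{GK}. If $u$ is orthogonal to all root
vectors, then $\langle K(I-zK)^{-1}f,u\rangle$ is an entire function of $z$ for
each $f$. It vanishes identically by the maximum principle, so $K^*u=0$. The
Fourier transform of $u$ is then an entire function which vanishes on a set of
positive measure, and hence $u=0$.

\medskip
\Note Taking tensor products extends Theorem~\ref{aperture} to mirrors of the
form $\Omega_1\times\Omega_2$ with product weights. We do not claim a basis
property for general $\Omega$, and the completeness problem for plane apertures
of general shape remains open.

\begin{thebibliography}{99}
\bibitem{AGZ} G. W. Anderson, A. Guionnet and O. Zeitouni, An Introduction to
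Random Matrices. Cambridge Univ. Press, 2010.
\bibitem{Be} M. V. Berry, Mode degeneracies and the Petermann excess-noise factor
for unstable lasers. J. Mod. Optics 50 (2003) 63--81.
\bibitem{BBIN} A. B\"ottcher, H. Brunner, A. Iserles and S. P. N{\o}rsett, On the
singular values and eigenvalues of the Fox-Li and related operators. New York J.
Math. 16 (2010) 539--561.
\bibitem{BD} J. Breuer and M. Duits, Central limit theorems for biorthogonal
ensembles and asymptotics of recurrence coefficients. J. Amer. Math. Soc. 30
(2017) 27--66.
\bibitem{Co} J. A. Cochran, The existence of eigenvalues for the integral
equations of laser theory. Bell System Tech. J. 44 (1965) 77--88.
\bibitem{CH} J. A. Cochran and E. W. Hinds, Eigensystems associated with the
complex-symmetric kernels of laser theory. SIAM J. Appl. Math. 26 (1974)
776--786.
\bibitem{D} E. B. Davies, Asymptotic behaviour of quasi-orthogonal polynomials.
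arXiv preprint, 2003.
\bibitem{DK} E. B. Davies and A. B. J. Kuijlaars, Spectral asymptotics of the
non-self-adjoint harmonic oscillator. J. London Math. Soc. 70 (2004) 420--426.
\bibitem{FL} A. G. Fox and T. Li, Resonant modes in a maser interferometer. Bell
System Tech. J. 40 (1961) 453--488.
\bibitem{GF} I. Gohberg and I. A. Feldman, Convolution Equations and Projection
Methods for their Solution. Amer. Math. Soc., 1974.
\bibitem{GK} I. Gohberg and M. G. Krein, Introduction to the Theory of Linear
Nonselfadjoint Operators. Amer. Math. Soc., 1969.
\bibitem{Gr} W. B. Gragg, The Pad\'e table and its relation to certain algorithms
of numerical analysis. SIAM Rev. 14 (1972) 1--62.
\bibitem{Ho} H. Hochstadt, On the eigenvalues of a class of integral equations
arising in laser theory. SIAM Rev. 8 (1966) 62--65.
\bibitem{IZ} C. Itzykson and J.-B. Zuber, The planar approximation II. J. Math.
Phys. 21 (1980) 411--421.
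\bibitem{Ki} F. Kittaneh, On Lipschitz functions of normal operators. Proc. Amer.
Math. Soc. 94 (1985) 416--418.
\bibitem{La} H. J. Landau, The notion of approximate eigenvalues applied to an
integral equation of laser theory. Quart. Appl. Math. 35 (1977) 165--172.
\bibitem{Ma} A. P. Magnus, Toeplitz matrix techniques and convergence of complex
weight Pad\'e approximants. J. Comput. Appl. Math. 19 (1987) 23--38.
\bibitem{Me} E. Meckes, On the approximate normality of eigenfunctions of the
Laplacian. Trans. Amer. Math. Soc. 361 (2009) 5377--5399.
\bibitem{NM} D. J. Newman and S. P. Morgan, Existence of eigenvalues of a class
of integral equations arising in laser theory. Bell System Tech. J. 43 (1964)
113--126.
\bibitem{Si} A. E. Siegman, Lasers. University Science Books, 1986.
\bibitem{Sl} D. Slepian, Prolate spheroidal wave functions, Fourier analysis and
uncertainty IV. Bell System Tech. J. 43 (1964) 3009--3057.
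\bibitem{SP} D. Slepian and H. O. Pollak, Prolate spheroidal wave functions,
Fourier analysis and uncertainty I. Bell System Tech. J. 40 (1961) 43--63.
\bibitem{SZ} G. W. Stewart and G. Zhang, Eigenvalues of graded matrices and the
condition numbers of a multiple eigenvalue. Numer. Math. 58 (1991) 703--712.
\bibitem{TE} L. N. Trefethen and M. Embree, Spectra and Pseudospectra. Princeton
Univ. Press, 2005.
\bibitem{Wi} H. Widom, Asymptotic behavior of the eigenvalues of certain integral
equations II. Arch. Rational Mech. Anal. 17 (1964) 215--229.
\end{thebibliography}

\end{document}
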